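\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newenvironment{claimproof}{\par\noindent Proof:\space}{\hfill$\blacksquare$\par\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\DC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\title{Entropy Inequalities from Small Doubling:\\
Tao's Monotonicity Conjecture, Subset Sums and Prime Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S_n$ be a sum of $n$ independent copies of a discrete random variable $X$
in a torsion-free abelian group. In 2010, Tao conjectured that
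$H(S_{n+1})-H(S_n)\ge\frac12\log\frac{n+1}{n}-o(1)$ as the Shannon entropy
$H(X)$ tends to infinity. He proved the case $n=1$, and Gavalakis later proved
the conjecture for log-concave distributions.

First, we prove the conjecture for every $n$ and every distribution. The
relative error is exponentially small in $H(X)$, with constants independent of
$n$. Second, we drop the assumption of identical distributions and obtain
asymptotically sharp discrete versions of the entropy power inequalities for
subset sums, in every dimension and over prime fields.

A counterexample would have constant doubling. We use Freiman's Theorem to find
a direction in which such a sum is smooth over many scales, and we prove a Fisher
information inequality that has a strict gain at each of these scales.
\end{abstract}

\section{Introduction}

The \emph{entropy} of a discrete random variable $X$ is
\[
  H(X)=\sum_x \Pr[X=x]\log\frac{1}{\Pr[X=x]} .
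\]
Suppose that $X$ takes values in an abelian group, and let $S_n$ be the sum of
$n$ independent copies of $X$. The increments $H(S_{n+1})-H(S_n)$ play the same
role for distributions that the growth of iterated sumsets plays for sets. They
vanish when $X$ is uniform on a finite subgroup. For a wide binomial distribution
on $\Z$ they are close to $\frac12\log\frac{n+1}{n}$. Tao conjectured that,
without torsion, no distribution of large entropy grows more slowly.

\begin{conjecture}[Tao \cite{Tao10}]\label{conj:tao}
For every $n\ge1$ and $\eps>0$ there is an $H_0$ such that every finitely
supported random variable $X$ in a torsion-free abelian group with $H(X)\ge H_0$
satisfies
\[
  H(S_{n+1})-H(S_n)\ \ge\ \frac12\log\frac{n+1}{n}-\eps .
\]
\end{conjecture}

In this paper we prove Conjecture~\ref{conj:tao}. We follow the strategy that
Randolph and W\k{e}grzycki \cite{RW24} apply to Subset Sum. Given a set of
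arbitrarily large integers with small doubling, they express it in the
coordinates supplied by Freiman's Theorem, where results on low-dimensional
integer programs become available. Here, Freiman's Theorem supplies a coordinate
along which the tools of continuous information theory become available.

\subsection{Related Work}

\subparagraph*{Differential Entropy.}
For real random variables with densities, the inequality in
Conjecture~\ref{conj:tao} holds with $\eps=0$. The case $n=1$ follows from the
Shannon--Stam entropy power inequality \cite{Sta59,Bla65}. The general case was
proved by Artstein, Ball, Barthe and Naor \cite{ABBN04}, and Madiman and Barron
\cite{MB07} extended it to arbitrary families of subset sums. Our treatment of
Fisher information builds on these proofs and on that of Courtade \cite{Cou16}.

\subparagraph*{Discrete Entropy.}
Tao \cite{Tao10} proved the case $n=1$ of his conjecture by means of an entropy
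version of Freiman's Theorem, so the use of that theorem in this setting goes
back to him. Haghighatshoar, Abbe and Telatar \cite{HAT14} gave a non-asymptotic
bound for two summands with a smaller constant. Gavalakis, Kontoyiannis and
Madiman \cite{GKM26} gave an analogue of Tao's theorem over prime fields.

For $n\ge2$, the results known to us assume log-concavity. Gavalakis \cite{Gav24}
proved the conjecture for log-concave distributions on $\Z$, with error
$O_n(H(X)e^{-H(X)})$. Fradelizi, Gavalakis and Rapaport \cite{FGR24} obtained
the constant $\frac d2\log\frac{n+1}{n}$ for isotropic log-concave distributions
on $\Z^d$. These proofs compare discrete and differential entropy at the scale of
the lattice, which requires smoothness that a general distribution does not have.

\subparagraph*{Entropy at Many Scales.}
The inverse theorems of Hochman \cite{Hoc14} and Varj\'u \cite{Var19} study the
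entropy of a convolution one scale at a time, and Kittle \cite{Kit24} does so
with Gaussian smoothing. We borrow this viewpoint, but use none of their theorems.

\subsection{Our Results}

All summands in this paper are discrete and have finite entropy. A torsion-free
abelian group $G$ embeds in the real vector space $G\otimes\R$, so we work in real
vector spaces. For a random variable $Y$ in such a space and $d\ge1$, let
\[
  H_d(Y)=\inf\{H(Y \bmod W)\;:\;W\text{ is a linear subspace with }\dim W<d\}.
\]
Thus $H_1(Y)=H(Y)$, and $H_d(Y)$ is large when $Y$ is spread out in at least $d$
dimensions.

\subparagraph*{Contribution 1: \emph{Tao's Conjecture with Exponentially Small Error.}}
\begin{theorem}\label{thm:tao}
For every $d\ge1$ there are constants $C,c>0$ such that, for every random variable
$X$ in a real vector space and every $n\ge1$,
\[
  H(S_{n+1})-H(S_n)\ \ge\ \bigl(d-Ce^{-cH_d(S_{n+1})}\bigr)\cdot\frac12\log\frac{n+1}{n}.
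\]
\end{theorem}
Since $H(S_{n+1})\ge H(X)$, the case $d=1$ proves Conjecture~\ref{conj:tao}, with
$H_0=O(\log(2/\eps))$ for $\eps\le1$ and all $n$ at once. Products of $d$ binomial
distributions show that the main term is optimal. We do not optimize $c$, and we
do not claim to improve the exponent of \cite{Gav24} in the log-concave case.

\subparagraph*{Contribution 2: \emph{Entropy Powers of Subset Sums.}}
Now let $X_1,\dots,X_m$ be independent, with arbitrary distributions. Write
$S_F=\sum_{i\in F}X_i$ for $F\subseteq[m]=\{1,\dots,m\}$, and $S=S_{[m]}$. For an
integer $r\ge1$, an \emph{$r$-family} is a family $\F$ of nonempty subsets of
$[m]$, repetitions allowed, in which each $i\in[m]$ belongs to at most $r$ members.

\begin{theorem}\label{thm:epi}
For all $m,d\ge1$ and $\eps\in(0,1]$ there is an $H_0$ with the following property.
If $X_1,\dots,X_m$ are independent random variables in a real vector space and
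$H_d(S)\ge H_0$, then every $r$-family $\F$ satisfies
\begin{equation}\label{eq:epi}
  \frac1r\sum_{F\in\F}e^{2H(S_F)/d}\ \le\ (1+\eps)\,e^{2H(S)/d}.
\end{equation}
\end{theorem}
This is the discrete counterpart of the Madiman--Barron inequality. Its simplest
case is $e^{2H(X)}+e^{2H(Y)}\le(1+o(1))e^{2H(X+Y)}$.

\subparagraph*{Contribution 3: \emph{Prime Fields.}}
In $\Z_p$ the entropy cannot grow beyond $\log p$. The same inequality holds as
long as it stays away from this limit.

\begin{theorem}\label{thm:prime}
For all $m\ge1$ and $\eps\in(0,1]$ there is an $H_0$ with the following property.
If $p$ is prime, $X_1,\dots,X_m$ are independent random variables in $\Z_p$, and
$H_0\le H(S)\le\log p-H_0$, then \eqref{eq:epi} holds with $d=1$ for every
$r$-family $\F$.
\end{theorem}

\subsection{Organization}

Section~\ref{sec:prelims} collects notation and known results.
Section~\ref{sec:freiman} uses Freiman's Theorem to find a range of smooth scales,
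and Section~\ref{sec:fisher} proves the Fisher information inequality.
Section~\ref{sec:growth} combines them to prove Theorems~\ref{thm:tao}
and~\ref{thm:epi}. Section~\ref{sec:prime} treats prime fields. One standard
lemma is proved in Appendix~\ref{apx:set}.

\section{Preliminaries}\label{sec:prelims}

\textbf{Notation.} Logarithms are natural. Constants hidden by $O_K$ and
$\Omega_K$ depend only on $K$. For a real random variable $\psi$, we write
$\|\psi\|^2=\E\psi^2$.

\medskip\noindent
\textbf{Entropy.} For independent $Y,Y',Y''$, the difference $H(Y+Y')-H(Y)$ is the
mutual information $I(Y';Y+Y')$. Data processing therefore gives the
Kaimanovich--Vershik inequality \cite{KV83}:
\begin{equation}\label{eq:kv}
  0\ \le\ H(Y+Y'+Y'')-H(Y+Y'')\ \le\ H(Y+Y')-H(Y).
\end{equation}

From now on all summands are finitely supported. This loses no generality. Let
$X_i^*$ equal $X_i$ on a large finite set and $0$ elsewhere. Replacing each $X_i$
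by $X_i^*$ changes every $H(S_F\bmod W)$ by at most $\sum_iH(X_i-X_i^*)$, which
tends to $0$ as the finite sets grow.

\medskip\noindent
\textbf{Additive Combinatorics.} A \emph{generalized arithmetic progression} (GAP)
of dimension $k$ and volume $L_1\cdots L_k$ is a set
$\{x_0+\ell_1y_1+\dots+\ell_ky_k:\ell_i\in\Z,\ 0\le\ell_i<L_i\}$. We use the
following two theorems; see \cite[Chapters 2 and 5]{TV06}.

\begin{theorem}[Freiman]\label{thm:freiman}
A nonempty finite subset $A$ of a torsion-free abelian group with
$|A+A|\le\DC|A|$ lies in a GAP of dimension $O_\DC(1)$ and volume $O_\DC(|A|)$.
\end{theorem}

\begin{theorem}[Balog--Szemer\'edi--Gowers]\label{thm:bsg}
Let $A_0$ be a nonempty finite subset of an abelian group in which
$a_1+a_2=a_3+a_4$ has at least $\delta|A_0|^3$ solutions. Then some
$A\subseteq A_0$ satisfies $|A|=\Omega_\delta(|A_0|)$ and $|A+A|=O_\delta(|A|)$.
\end{theorem}

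\noindent
\textbf{Gaussian Noise Along a Line.} Fix a real vector space $V$, a nonzero
$y\in V$, and a linear functional $\pi$ with $\pi(y)=1$. For a finitely supported
$Y$ in $V$, let $\bar Y=Y\bmod\R y$. Let $N$ be an independent centered real
Gaussian of variance $t>0$. The entropy of $Y+Ny$, relative to Lebesgue measure on
each coset of $\R y$, is
\[
  h_Y(t)=H(\bar Y)+h\bigl(\pi(Y)+N\mid\bar Y\bigr),
\]
where $h$ denotes differential entropy. The \emph{score} of $Y+Ny$ is
$\psi=\E[N\mid Y+Ny]/t$. Differentiating the density shows that $-\psi$ is its
logarithmic derivative in the direction $y$. We define the \emph{Fisher
information} and its normalized form by
\[
  J_Y(t)=\|\psi\|^2,\qquad j_Y(t)=tJ_Y(t)\in[0,1].
\]
A small value of $j_Y(t)$ means that $Y$ looks smooth along $y$ at scale $\sqrt t$.

\begin{lemma}\label{lem:noise}
Let $Y$ and $Y'$ be independent and finitely supported.
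\begin{enumerate}[label=(\alph*),nosep]
\item $\frac{d}{dt}h_Y(t)=\frac12J_Y(t)$, and
$h_Y(t)-\frac12\log(2\pi et)\to H(\bar Y)$ as $t\to\infty$.
\item Let $N,N'$ be further independent centered Gaussians of variances $t>0$ and
$t'\ge0$, and let $\psi$ be the score of $Y+Ny$. Then the score of
$T=Y+Y'+(N+N')y$ is $\E[\psi\mid T]$. In particular, $J_{Y+Y'}(t+t')\le J_Y(t)$.
\item The function $h_{Y+Y'}(t)-h_Y(t)$ is non-increasing and lies between $0$ and
$H(Y+Y')-H(Y)$.
\item $j_Y(t)\le2\int_{t/e}^tJ_Y(s)\,ds$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The derivative is de Bruijn's identity \cite{Sta59}, applied for each value of
$\bar Y$. For the limit, let $\sigma^2$ be the variance of $\pi(Y)$. Then
$h_Y(t)-H(\bar Y)-h(N)$ lies between $0$ and $\frac12\log(1+\sigma^2/t)$.

(b) By independence, $t\psi=\E[N\mid Y+Ny,\,Y'+N'y]$, so
$\E[\psi\mid T]=\E[N\mid T]/t$. Moreover,
$\E[N\mid Y,Y',N+N']=\frac{t}{t+t'}(N+N')$. Hence
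$\E[\psi\mid T]=\E[N+N'\mid T]/(t+t')$.

(c) Monotonicity follows from (a) and (b). The difference equals $I(Y';Y+Y'+Ny)$,
which lies between $0$ and $I(Y';Y+Y')$.

(d) By (b), $J_Y$ is non-increasing, and $1-1/e>1/2$.
\end{proof}

\noindent
\textbf{Weighted Families.} Let $\kappa\in(0,1]$. A \emph{$\kappa$-weighting} of an
$r$-family $\F$ assigns a number $\tau_F\in[\kappa,1]$ to each member so that
$\sum_F\tau_F=r$. We put $w_F=\tau_F/r$ and $q=|\F|-r=\sum_F(1-\tau_F)$, and define
\[
  \Delta=\sum_{F\in\F}w_F\bigl(H(S)-H(S_F)\bigr),\qquad
  \Gamma=\frac12\sum_{F\in\F}w_F\log\frac1{\tau_F}.
\]
Both are nonnegative. Since $\tau\log(1/\tau)\le1-\tau$, we have
\begin{equation}\label{eq:q}
  q\ \ge\ 2r\Gamma .
\end{equation}
The main example has $m=n+1$ identically distributed summands, $\F$ consisting of
all $n$-element subsets, $r=n$, and $\tau_F=\frac n{n+1}$. This is a
$\frac12$-weighting with $\Delta=H(S_{n+1})-H(S_n)$ and
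$\Gamma=\frac12\log\frac{n+1}{n}$.

\section{Smooth Scales from Freiman's Theorem}\label{sec:freiman}

Let $S'$ denote an independent copy of $S$. We say that $S$ has \emph{doubling at
most $K$} if $H(S+S')\le H(S)+K$. The goal of this section is the following result.

\begin{theorem}\label{thm:window}
Let $S$ be a random variable in a real vector space with doubling at most $K$, and
suppose that $H(S)$ is sufficiently large in terms of $K$. Then there are a
direction $y\ne0$ and an interval $[a,b]\subset(0,\infty)$ with
$\log(b/a)=\Omega_K(H(S))$ such that
\[
  \int_a^bJ_S(t)\,dt\le\frac14\qquad\text{and}\qquad
  j_S(t)\le\frac12\ \text{ for all }t\in[a,b].
\]
\end{theorem}

The proof has three steps.
\begin{itemize}[nosep]
\item \emph{Step 1}: We pass from $S$ to a set with constant doubling.
\item \emph{Step 2}: We place this set in a GAP. Spreading $S$ along the longest
side of the GAP then adds only a constant to its entropy.
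\item \emph{Step 3}: This constant is shared among $\Omega_K(H(S))$ scales, so some
long run of scales receives little of it.
\end{itemize}

Step 1 is known; see \cite{Tao10,GMT25}. We prove the form we need in
Appendix~\ref{apx:set}.

\begin{lemma}\label{lem:set}
Let $S$ be a random variable in an abelian group with doubling at most $K$. There
is a finite set $A$ such that, for $U$ uniform on $A$ and independent of $S$,
\[
  |A+A|=O_K(|A|),\qquad\bigl|\log|A|-H(S)\bigr|=O_K(1),\qquad H(S+U)\le H(S)+O_K(1).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
Take $A$ and $U$ from Lemma~\ref{lem:set}. By Theorem~\ref{thm:freiman}, $A$ lies
in a GAP $P$ of dimension $k=O_K(1)$ and volume $O_K(|A|)$. Discard any generator
equal to zero. Some generator remains, because $|A|\ge2$. Let $L$ be the largest
remaining side length and $y$ its generator. The volume is at least $|A|$, so
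$\log L\ge\frac1k\log|A|=\Omega_K(H(S))$.

Let $R$ be independent and uniform on $\{0,\dots,L-1\}$. Adding $Ry$ to an element
of $P$ at most doubles the range of one coordinate. Hence $U+Ry$ takes $O_K(|A|)$
values, and $H(U+Ry)-H(U)=O_K(1)$. By \eqref{eq:kv},
\begin{equation}\label{eq:ap}
\begin{aligned}
  H(S+Ry)&\le H(S+U+Ry)\\
  &\le H(S+U)+H(U+Ry)-H(U)\le H(S)+O_K(1).
\end{aligned}
\end{equation}

Next we replace $R$ by a Gaussian. Let $Z$ be a standard Gaussian. The density of
$R+Z$ is at most $2/L$, and the variance of $R+LZ$ is at most $2L^2$. Thus
\[
  h_{Ry}(L^2)-h_{Ry}(1)\le\tfrac12\log(4\pi eL^2)-\log(L/2)<3.
\]
By Lemma~\ref{lem:noise}(a,b), also $h_{S+Ry}(L^2)-h_{S+Ry}(1)<3$.
Lemma~\ref{lem:noise}(c) and \eqref{eq:ap} now give
\[
  h_S(L^2)\le h_{S+Ry}(L^2)\le h_{S+Ry}(1)+3\le h_S(1)+O_K(1).
\]
Therefore $\int_1^{L^2}J_S(t)\,dt\le M$ for a positive integer $M=O_K(1)$.

Split $[1,L^2]$ into $4M$ intervals of equal logarithmic length. On one of them,
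say $[a/e,b]$, the integral of $J_S$ is at most $1/4$. Lemma~\ref{lem:noise}(d)
gives $j_S\le1/2$ on $[a,b]$, and $\log(b/a)=\frac{\log L}{2M}-1=\Omega_K(H(S))$.
\end{proof}

As in the reduction of \cite{RW24}, the magnitudes of the generators play no role,
and the GAP coordinates need not be unique.

\section{Fisher Information with Shared Noise}\label{sec:fisher}

Fix a direction $y$ and a $\kappa$-weighting, and write $J=J_S$ and $j=j_S$. The
continuous proofs divide the Gaussian noise into independent pieces and give each
piece to only $r$ of the subset sums. We instead let a fraction $\rho$ of the noise
be shared by all of them. For $\rho\in[0,1]$, put
\[
  \lambda_F=\lambda_F(\rho)=\rho+(1-\rho)\tau_F\in[\tau_F,1].
\]

\begin{lemma}\label{lem:fisher}
For all $t>0$ and $\rho\in[0,1]$,
\[
  \sum_{F\in\F}w_F\,j_{S_F}(\lambda_Ft)\ \ge\
  j(t)\left[1+\frac{q\rho}{r}\Bigl(1-j(t)-\rho-\frac{\rho}{4\kappa}\Bigr)\right].
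\]
\end{lemma}

The case $\rho=0$ is the inequality behind \cite{ABBN04,MB07}. A small positive
$\rho$ gives a strict gain whenever $j(t)$ is bounded away from $1$. This gain is
the source of our exponential error bound.

\begin{proof}
Lay half-open intervals of lengths $\tau_F$ end to end to fill $[0,r)$, and reduce
them modulo $1$. We obtain sets $E_F\subseteq[0,1)$ of measure $\tau_F$. Since
$\tau_F\le1$, each point lies in exactly $r$ of them. Their endpoints cut $[0,1)$
into finitely many cells $Q$. Take independent centered Gaussians $G_0$ of variance
$\rho t$ and $G_Q$ of variance $(1-\rho)t|Q|$, and set
\[
  N=G_0+\sum_QG_Q,\qquad N_F=G_0+\sum_{Q\subseteq E_F}G_Q .
\]
These have variances $t$ and $\lambda_Ft$. Let $\psi$ and $\psi_F$ be the scores of
$S+Ny$ and $S_F+N_Fy$.

We say that $F$ \emph{sees} $G_0$, the variables $X_i$ with $i\in F$, and the
variables $G_Q$ with $Q\subseteq E_F$. Let $v_F$ be the squared norm of the
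conditional expectation of $\psi$ given the variables that $F$ sees.

\begin{claim}\label{claim:var}
$\sum_Fv_F\le\bigl(r+q\rho\,j(t)+q\rho^2\bigr)J(t)$.
\end{claim}
\begin{claimproof}
Take the orthogonal Hoeffding decomposition \cite{ES81} of $\psi$. It has one
component for each subset of the independent variables $G_0,G_Q,X_i$, and $v_F$ is
the sum of the squared norms of those components whose variables are all seen by
$F$. The constant component is $\E\psi=0$. The component $\E[\psi\mid G_0]$ is
counted $|\F|=r+q$ times. Every other component is counted at most $r$ times. Hence
\[
  \sum_Fv_F\le rJ(t)+q\,\|\E[\psi\mid G_0]\|^2 .
\]

The score $\psi$ is a function of $(S,N)$, and $S$ is independent of $(N,G_0)$. So
$\E[\psi\mid G_0]=\E[\phi\mid G_0]$, where $\phi=\E[\psi\mid N]$. Expand $\phi$ in
the orthonormal Hermite polynomials of $N/\sqrt t$, with coefficients $c_k$. Then
$c_0=0$ and $\sum_kc_k^2\le J(t)$. The definition of the score gives
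$\E[\psi N]=t\|\psi\|^2$, so $c_1^2=tJ(t)^2=j(t)J(t)$. Since $G_0$ carries a
fraction $\rho$ of the variance of $N$, Mehler's formula yields
\[
  \|\E[\phi\mid G_0]\|^2=\sum_{k\ge1}\rho^kc_k^2\le\bigl(\rho\,j(t)+\rho^2\bigr)J(t).
\]
The two displays prove the claim.
\end{claimproof}

By Lemma~\ref{lem:noise}(b), $\psi=\E[\psi_F\mid S+Ny]$, so $J(t)=\E[\psi\psi_F]$.
The score $\psi_F$ depends only on variables that $F$ sees. Cauchy--Schwarz
therefore gives $J(t)^2\le v_FJ_{S_F}(\lambda_Ft)$, and AM--GM gives
\begin{equation}\label{eq:amgm}
  \tau_F\lambda_FJ_{S_F}(\lambda_Ft)\ \ge\ 2\sqrt{\tau_F\lambda_F}\,J(t)-v_F .
\end{equation}
Because $\lambda_F-\tau_F=\rho(1-\tau_F)$ and $\lambda_F\ge\tau_F\ge\kappa$,
\[
  2\sqrt{\tau_F\lambda_F}
  =\tau_F+\lambda_F-\frac{(\lambda_F-\tau_F)^2}{(\sqrt{\lambda_F}+\sqrt{\tau_F})^2}
  \ \ge\ 2\tau_F+\Bigl(\rho-\frac{\rho^2}{4\kappa}\Bigr)(1-\tau_F).
\]
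The right side sums to $2r+q(\rho-\rho^2/(4\kappa))$ over $F\in\F$. To finish, sum
\eqref{eq:amgm} over $F$, apply Claim~\ref{claim:var}, and multiply by $t/r$.
\end{proof}

\section{Entropy Growth with Constant Doubling}\label{sec:growth}

Theorems~\ref{thm:tao} and~\ref{thm:epi} both follow from one weighted inequality.

\begin{theorem}\label{thm:main}
For all $d\ge1$ and $\kappa\in(0,1]$ there are $C,c>0$ such that, for all independent
$X_1,\dots,X_m$ in a real vector space and every $\kappa$-weighting of an $r$-family,
\[
  \Delta\ \ge\ \bigl(d-Ce^{-cH_d(S)}\bigr)\,\Gamma .
\]
\end{theorem}

The statement is trivial when $\Gamma=0$, so we assume $\Gamma>0$ while proving it.

\subsection{Reduction to Constant Doubling}

\begin{lemma}\label{lem:doubling}
In any abelian group, $S$ has doubling at most $\Delta/(2\kappa\Gamma)$.
\end{lemma}
\begin{proof}
Let $X_1',\dots,X_m'$ be independent copies of the summands, with subset sums $S'_E$.
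Put $\delta_i=H(S+S'_{[i]})-H(S+S'_{[i-1]})\ge0$, so that
$\sum_i\delta_i=H(S+S')-H(S)$. Fix $F\in\F$ and let $E=[m]\setminus F$. Add the
variables $X'_i$ with $i\in E$ to $S$ in increasing order of $i$. By \eqref{eq:kv},
each raises the entropy by at least $\delta_i$. Using \eqref{eq:kv} once more,
\[
  \sum_{i\in E}\delta_i\le H(S+S'_E)-H(S)\le H(S_F+S'_E)-H(S_F)=H(S)-H(S_F).
\]
Each $i$ is missed by at least $q$ members of $\F$, and $w_F\ge\kappa/r$. Summing over
$F$ gives $q\sum_i\delta_i\le r\Delta/\kappa$. The lemma follows from \eqref{eq:q}.
\end{proof}

\subsection{Removing One Direction}

Let $\bar\Delta$ be the value of $\Delta$ for the variables $\bar X_i=X_i\bmod\R y$.
We show that a smooth direction contributes almost all of one $\Gamma$.

\begin{lemma}\label{lem:direction}
Let $\ell=1+\log(1/\kappa)$. Suppose that $j\le1/2$ on $[a,b]$, that
$\int_a^bJ(t)\,dt\le1/4$, and that $k_0=\lfloor\log(b/a)/(2\ell)\rfloor\ge1$. Then
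\[
  \Delta\ \ge\ \bar\Delta+
  \left[1-\frac1{2\kappa}\Bigl(1+\frac{\kappa^2}{40}\Bigr)^{1-k_0}\right]\Gamma .
\]
\end{lemma}
\begin{proof}
Define $\eta$ by $\Delta=\bar\Delta+(1-\eta)\Gamma$. We may assume $\eta>0$.

\begin{claim}\label{claim:flow}
Whenever $a\le t_1\le t_2\le b$,
\[
  \eta+\frac{\kappa}{20}\int_{t_1}^{t_2}J(t)\,dt\ \le\ \frac{j(\kappa t_1)+j(t_2)}{\kappa}.
\]
\end{claim}
\begin{claimproof}
With $\lambda_F=\lambda_F(\rho)$, consider two smoothed versions of $\Delta$:
\[
  \Theta_\rho(t)=\sum_Fw_F\bigl(h_S(\lambda_Ft)-h_{S_F}(\lambda_Ft)\bigr),\qquad
  \Delta_\rho(t)=\sum_Fw_F\bigl(h_S(t)-h_{S_F}(\lambda_Ft)\bigr).
\]
The first is controlled by data processing, and the second by Lemma~\ref{lem:fisher}.
At a smooth scale they are close. Indeed, $J$ is non-increasing, so
$0\le h_S(t)-h_S(\lambda_Ft)\le\frac12(1-\lambda_F)\,tJ(\kappa t)$. Since
$1-\lambda_F\le\log(1/\tau_F)$, this gives
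\begin{equation}\label{eq:switch}
  0\ \le\ \Delta_\rho(t)-\Theta_\rho(t)\ \le\ \frac{\Gamma}{\kappa}\,j(\kappa t).
\end{equation}
By Lemma~\ref{lem:noise}(a),
\[
  -\frac{d}{dt}\Delta_\rho(t)=\frac1{2t}\Bigl(\sum_Fw_F\,j_{S_F}(\lambda_Ft)-j(t)\Bigr).
\]

For $\rho=0$, Lemma~\ref{lem:fisher} shows that $\Delta_0$ is non-increasing. By
Lemma~\ref{lem:noise}(a), its limit at infinity is $\bar\Delta+\Gamma$. Hence
$\Delta_0(t)\ge\bar\Delta+\Gamma$ for all $t>0$.

Now fix $\rho=\kappa/5$. On $[a,b]$ we have
$1-j(t)-\rho-\frac{\rho}{4\kappa}\ge\frac14$. Lemma~\ref{lem:fisher} and \eqref{eq:q}
then give $-\frac{d}{dt}\Delta_\rho(t)\ge\frac{\kappa\Gamma}{20}J(t)$ on this interval.
Using Lemma~\ref{lem:noise}(c) and \eqref{eq:switch},
\[
  \Delta\ \ge\ \Theta_\rho(t_1)\ \ge\ \Delta_\rho(t_1)-\frac\Gamma\kappa j(\kappa t_1)
  \ \ge\ \Delta_\rho(t_2)+\frac{\kappa\Gamma}{20}\int_{t_1}^{t_2}J(t)\,dt
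  -\frac\Gamma\kappa j(\kappa t_1).
\]
Finally, $\lambda_Ft_2\le t_2\le\tau_Ft_2/\kappa$. So Lemma~\ref{lem:noise}(c) and
\eqref{eq:switch} also give
\[
  \Delta_\rho(t_2)\ \ge\ \Theta_\rho(t_2)\ \ge\ \Theta_0(t_2/\kappa)
  \ \ge\ \Delta_0(t_2/\kappa)-\frac\Gamma\kappa j(t_2)
  \ \ge\ \bar\Delta+\Gamma-\frac\Gamma\kappa j(t_2).
\]
Combine the last two displays and divide by $\Gamma$.
\end{claimproof}

The claim forces the integral of $J$ to grow geometrically on nested intervals. Let
$t_*=\sqrt{ab}$, and for $0\le k\le k_0$ set
\[
  I_k=[t_*e^{-k\ell},\,t_*e^{k\ell}]\subseteq[a,b],\qquad\Phi_k=\int_{I_k}J(t)\,dt.
\]
For $k<k_0$, let $t_1$ be the left endpoint of $I_k$ and $t_2$ the right endpoint of
$I_{k+1}$. Up to endpoints, the intervals $[\kappa t_1/e,\kappa t_1]$ and $[t_2/e,t_2]$
lie in the left and right parts of $I_{k+1}\setminus I_k$, respectively. By
Lemma~\ref{lem:noise}(d), $j(\kappa t_1)+j(t_2)\le2(\Phi_{k+1}-\Phi_k)$.
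Claim~\ref{claim:flow} now yields
\[
  \Phi_{k+1}\ \ge\ \Bigl(1+\frac{\kappa^2}{40}\Bigr)\Phi_k+\frac{\kappa\eta}{2}.
\]
Thus $\frac14\ge\Phi_{k_0}\ge\frac{\kappa\eta}{2}(1+\kappa^2/40)^{k_0-1}$, which is the
required bound on $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on $d$, with all constants depending only on $d$ and $\kappa$. We may
assume that $H(S)$ exceeds any fixed constant. Otherwise $H_d(S)\le H(S)$ is bounded,
and a large $C$ makes the right side negative. We may also assume $\Delta<d\Gamma$.

By Lemma~\ref{lem:doubling}, $S$ has doubling at most $d/(2\kappa)$.
Theorem~\ref{thm:window} gives a direction $y$ and an interval to which
Lemma~\ref{lem:direction} applies with $k_0=\Omega_{d,\kappa}(H(S))$. Hence, for some
constants $C_1,c_1>0$,
\[
  \Delta\ \ge\ \bar\Delta+\bigl(1-C_1e^{-c_1H(S)}\bigr)\Gamma .
\]
For $d=1$ we are done, since $\bar\Delta\ge0$. For $d\ge2$, a subspace of $V/\R y$ of
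dimension less than $d-1$ pulls back to a subspace of $V$ of dimension less than $d$.
So $H_{d-1}(\bar S)\ge H_d(S)$, and the induction hypothesis gives
$\bar\Delta\ge(d-1-C_2e^{-c_2H_d(S)})\Gamma$. Take $C\ge C_1+C_2$ and $c=\min(c_1,c_2)$.
\end{proof}

\subsection{Monotonicity and Entropy Powers}

\begin{proof}[Proof of Theorem~\ref{thm:tao}]
Apply Theorem~\ref{thm:main} to the example at the end of Section~\ref{sec:prelims}.
There $\kappa=1/2$ for every $n$, so the constants depend only on $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:epi}]
Suppose that \eqref{eq:epi} fails. Put $x_F=e^{2(H(S_F)-H(S))/d}\in(0,1]$, so that
$\sum_Fx_F>(1+\eps)r$. Delete every member with $x_F<\eps/(2m)$. Because $|\F|\le mr$,
the remaining sum equals $\beta r$ for some $\beta$ with $1+\eps/2<\beta\le m$.

The numbers $\tau_F=x_F/\beta$ form a $\kappa$-weighting of the remaining family, with
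$\kappa=\eps/(2m^2)$. For this weighting,
\begin{equation}\label{eq:violate}
  \Delta=\frac d2\sum_Fw_F\log\frac1{\beta\tau_F}=d\,\Gamma-\frac d2\log\beta .
\end{equation}
Since $\Gamma\le\frac12\log(1/\kappa)$, Theorem~\ref{thm:main} gives
$d\log(1+\eps/2)\le Ce^{-cH_d(S)}\log(1/\kappa)$. This bounds $H_d(S)$ in terms of $m$,
$d$ and $\eps$.
\end{proof}

\section{Entropy Growth over Prime Fields}\label{sec:prime}

We reduce Theorem~\ref{thm:prime} to the integer case. The tool is the following
Freiman-type rectification theorem.

\begin{theorem}[Bilu--Lev--Ruzsa \cite{BLR98}, Green--Ruzsa \cite{GR06}]\label{thm:rect}
For all $\DC\ge1$ and $\eta>0$ there is an $\alpha>0$ with the following property. If
$p$ is prime and $B\subseteq\Z_p$ satisfies $|B+B|\le\DC|B|$ and $|B|\le\alpha p$, then
$B$ lies in an arithmetic progression of length at most $\eta p$.
\end{theorem}

\begin{lemma}\label{lem:lift}
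For all $m$, $K$ and $\delta>0$ there is an $H_0$ with the following property. Let
$X_1,\dots,X_m$ be independent in $\Z_p$, and suppose that $S$ has doubling at most $K$
and $H(S)\le\log p-H_0$. Then there are independent integer random variables
$\tilde X_1,\dots,\tilde X_m$ with $H(\tilde S)\le H(S)+\delta$ and
$H(\tilde S_F)\ge H(S_F)$ for all $F\subseteq[m]$.
\end{lemma}
\begin{proof}
Fix $\eta\in(0,1/m)$, sufficiently small in terms of $m$ and $\delta$. Let $\mu$ be the
law of $S$, and take $A$ and $U$ from Lemma~\ref{lem:set}. Since
$\Pr[S+U=z]=\mu(z-A)/|A|$,
\[
  \E\log\frac1{\mu(S+A-A)}\ \le\ \E\log\frac1{\mu(S+U-A)}=H(S+U)-\log|A|\ \le\ M
\]
for some positive $M=O_K(1)$. Call $x$ \emph{heavy} if $\mu(x+A-A)\ge e^{-M/\eta}$. By
Markov's inequality, $S$ is heavy with probability at least $1-\eta$.

We now use Ruzsa's covering argument. Choose a maximal set $T$ of heavy points for which
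the sets $x+A-A$ are disjoint. Then $|T|\le e^{M/\eta}$, and every heavy point lies in
$B=T+2A-2A$, where $kA$ denotes the $k$-fold sumset. The Pl\"unnecke--Ruzsa inequality
\cite{TV06} states that $|kA-kA|\le\DC^{2k}|A|$ when $|A+A|\le\DC|A|$. It gives
\[
  |A|\le|B|\le|B+B|\le|T|^2\,|4A-4A|=O_{K,\eta}(|A|).
\]
Moreover, $|A|=O_K(e^{-H_0}p)$. For large $H_0$, Theorem~\ref{thm:rect} therefore places
$B$ in a progression of length at most $\eta p$.

Multiply all summands by the inverse of its common difference. Then $S$ lies in an
interval of length at most $\eta p$ with probability at least $1-\eta$. Fixing suitable
values of the other summands shows that the same holds for each $X_i$. After translating
each $X_i$, we may assume that its interval is contained in $[0,\eta p]$. None of these
operations changes any $H(S_F)$.

Let $\tilde X_i$ be the representative of $X_i$ in $\{0,\dots,p-1\}$. Then $\tilde S_F$
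determines $S_F$, so $H(\tilde S_F)\ge H(S_F)$. Also
$H(\tilde S)\le H(S)+H(\lfloor\tilde S/p\rfloor)$. The variable $\lfloor\tilde S/p\rfloor$
takes at most $m$ values and is zero with probability at least $1-m\eta$. By the choice of
$\eta$, its entropy is at most $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
Suppose that \eqref{eq:epi} fails with $d=1$. The weighting constructed in the proof of
Theorem~\ref{thm:epi} satisfies $0\le\Delta<\Gamma$, by \eqref{eq:violate}. So $S$ has
doubling at most $m^2/\eps$, by Lemma~\ref{lem:doubling}. Choose $\delta>0$ with
$(1+\eps/2)e^{2\delta}\le1+\eps$ and apply Lemma~\ref{lem:lift}. We have
$H(\tilde S)\ge H(S)\ge H_0$. For large $H_0$, Theorem~\ref{thm:epi} with error $\eps/2$
gives
\[
  \frac1r\sum_{F\in\F}e^{2H(S_F)}\le\frac1r\sum_{F\in\F}e^{2H(\tilde S_F)}
  \le(1+\eps/2)\,e^{2H(\tilde S)}\le(1+\eps)\,e^{2H(S)},
\]
a contradiction.
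\end{proof}

\begin{thebibliography}{ABBN04}\small

\bibitem[ABBN04]{ABBN04} S.~Artstein, K.~Ball, F.~Barthe and A.~Naor. Solution of
Shannon's problem on the monotonicity of entropy. \emph{J. Amer. Math. Soc.} 17, 2004.

\bibitem[Bla65]{Bla65} N.~Blachman. The convolution inequality for entropy powers.
\emph{IEEE Trans. Inform. Theory} 11, 1965.

\bibitem[BLR98]{BLR98} Y.~Bilu, V.~Lev and I.~Ruzsa. Rectification principles in additive
number theory. \emph{Discrete Comput. Geom.} 19, 1998.

\bibitem[Cou16]{Cou16} T.~Courtade. Monotonicity of entropy and Fisher information: a quick
proof via maximal correlation. \emph{Commun. Inf. Syst.} 16, 2016.

\bibitem[ES81]{ES81} B.~Efron and C.~Stein. The jackknife estimate of variance.
\emph{Ann. Statist.} 9, 1981.

\bibitem[FGR24]{FGR24} M.~Fradelizi, L.~Gavalakis and M.~Rapaport. On the monotonicity of
discrete entropy for log-concave random vectors on $\Z^d$. Preprint, 2024.

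\bibitem[Gav24]{Gav24} L.~Gavalakis. Approximate discrete entropy monotonicity for
log-concave sums. \emph{Combin. Probab. Comput.} 33, 2024.

\bibitem[GKM26]{GKM26} L.~Gavalakis, I.~Kontoyiannis and M.~Madiman. Entropy lower bounds
and sum-product phenomena. Preprint, 2026.

\bibitem[GMT25]{GMT25} B.~Green, F.~Manners and T.~Tao. Sumsets and entropy revisited.
\emph{Random Structures Algorithms} 66, 2025.

\bibitem[GR06]{GR06} B.~Green and I.~Ruzsa. Sets with small sumset and rectification.
\emph{Bull. London Math. Soc.} 38, 2006.

\bibitem[HAT14]{HAT14} S.~Haghighatshoar, E.~Abbe and E.~Telatar. A new entropy power
inequality for integer-valued random variables. \emph{IEEE Trans. Inform. Theory} 60, 2014.

\bibitem[Hoc14]{Hoc14} M.~Hochman. On self-similar sets with overlaps and inverse theorems
for entropy. \emph{Ann. of Math.} 180, 2014.

\bibitem[Kit24]{Kit24} S.~Kittle. Absolutely continuous self-similar measures with
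exponential separation. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 57, 2024.

\bibitem[KV83]{KV83} V.~Kaimanovich and A.~Vershik. Random walks on discrete groups:
boundary and entropy. \emph{Ann. Probab.} 11, 1983.

\bibitem[MB07]{MB07} M.~Madiman and A.~Barron. Generalized entropy power inequalities and
monotonicity properties of information. \emph{IEEE Trans. Inform. Theory} 53, 2007.

\bibitem[RW24]{RW24} T.~Randolph and K.~W\k{e}grzycki. Parameterized algorithms on integer
sets with small doubling: Integer Programming, Subset Sum and $k$-SUM. In \emph{ESA}, 2024.

\bibitem[Sta59]{Sta59} A.~Stam. Some inequalities satisfied by the quantities of information
of Fisher and Shannon. \emph{Information and Control} 2, 1959.

\bibitem[Tao10]{Tao10} T.~Tao. Sumset and inverse sumset theory for Shannon entropy.
\emph{Combin. Probab. Comput.} 19, 2010.

\bibitem[TV06]{TV06} T.~Tao and V.~Vu. \emph{Additive Combinatorics}. Cambridge University
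Press, 2006.

\bibitem[Var19]{Var19} P.~Varj\'u. Absolute continuity of Bernoulli convolutions for
algebraic parameters. \emph{J. Amer. Math. Soc.} 32, 2019.

\end{thebibliography}

\appendix
\section{Proof of Lemma~\ref{lem:set}}\label{apx:set}

Let $f$ and $g$ be the probability mass functions of $S$ and $S+S'$. Write $H=H(S)$ and
$\iota(x)=\log(1/f(x))$. We first show that $f$ is roughly constant on most of its mass.

\begin{claim}\label{claim:flat}
$\E|\iota(S)-H|\le2K+2$.
\end{claim}
\begin{claimproof}
Let $Y$ be whichever of $S$ and $S'$ has the smaller value of $\iota$, taking $S$ in a tie.
The pair $(S,S')$ is determined by $S+S'$, $Y$ and one bit, so $2H\le H+K+H(Y)+\log2$. By
Gibbs' inequality,
\[
  H(Y)\le\E\,\iota(Y)=H-\tfrac12\E|\iota(S)-\iota(S')|.
\]
Hence $\E|\iota(S)-\iota(S')|\le2K+2\log2$. The claim follows from Jensen's inequality,
since $\E\,\iota(S')=H$.
\end{claimproof}

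Next let $D=\log\bigl(f(S)/g(S+S')\bigr)$. Then $\E D=H(S+S')-H\le K$. Summing over the
support of $f$, we also have $\E e^{-D}=\sum_{s,s'}f(s')g(s+s')\le1$. As
$\max(D,0)\le D+e^{-D}$, it follows that $\E\max(D,0)\le K+1$.

Set $u=20(K+1)$, and define
\[
  A_0=\{x:|\iota(x)-H|\le u\},\qquad T=\{z:g(z)\ge e^{-H-2u}\}.
\]
By Claim~\ref{claim:flat} and Markov's inequality, $\Pr[S\notin A_0]\le1/10$ and
$\Pr[D>u]\le1/20$. Thus $0.9\,e^{H-u}\le|A_0|\le e^{H+u}$, and clearly $|T|\le e^{H+2u}$.

With probability at least $3/4$ we have $S,S'\in A_0$ and $D\le u$, and then $S+S'\in T$.
Each pair in $A_0^2$ has probability at most $e^{-2H+2u}$. So at least $\frac34e^{2H-2u}$
such pairs have their sum in $T$. By Cauchy--Schwarz, the number of solutions to
$a_1+a_2=a_3+a_4$ in $A_0$ is at least
\[
  \frac{\bigl(\frac34e^{2H-2u}\bigr)^2}{|T|}\ \ge\ \tfrac12e^{3H-6u}\ \ge\ \tfrac12e^{-9u}|A_0|^3 .
\]
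Theorem~\ref{thm:bsg} gives a set $A\subseteq A_0$ with $|A|=\Omega_K(|A_0|)$ and
$|A+A|=O_K(|A|)$. This proves the first two assertions.

For the third, put $\alpha=|A|e^{-H-u}=\Omega_K(1)$. Since $f\ge\alpha/|A|$ on $A$, the law
of $S'$ is a mixture in which the uniform distribution on $A$ has weight $\alpha$. Entropy
is concave, and adding an independent variable does not decrease it. Therefore
\[
  H+K\ \ge\ H(S+S')\ \ge\ \alpha H(S+U)+(1-\alpha)H,
\]
and so $H(S+U)\le H+K/\alpha=H+O_K(1)$. \qed

\end{document}
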